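\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Beyond the Weyl exponent for a double Dirichlet series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For characters $\psi,\psi'$ modulo $8$ let
\[
 Z(s,w;\psi,\psi') := \zeta_2(2s+2w-1)\sum_{m,n \text{ odd}} \leg{m}{n}\frac{\psi(n)\psi'(m)}{m^w n^s}.
\]
Blomer bounded the continuation of this series by $|sw(s+w)|^{1/6+\eps}$ for $\Re s=\Re w=1/2$. We show that
\[
 Z(s,w;\psi,\psi')\ll |sw(s+w)|^{3/19+\eps},
\]
and we obtain the exponent $5/36$ when $|s|$, $|w|$ and $|s+w|$ are of comparable size. The uniform exponent improves to $1/7$ on the Lindel\"of hypothesis for real Dirichlet characters, which follows from the recently announced proof of the generalized Riemann hypothesis.
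\end{abstract}

\maketitle

\section{Introduction}

The sixth root of the conductor is a persistent barrier in the subconvexity problem. For the Riemann zeta-function it can be passed with the theory of exponential sums, see for instance \cite{BI}. In degree two it was reached by Good \cite{Go}, and a small further saving has been obtained only lately \cite{HMSS}. This paper is concerned with the same barrier for a multiple Dirichlet series, where no Euler product is available.

Let $\psi,\psi'$ be characters modulo $8$, and for $\Re s,\Re w>1$ put
\begin{equation}\label{defZ}
 Z(s,w;\psi,\psi') := \zeta_2(2s+2w-1)\sum_{m,n \text{ odd}} \leg{m}{n}\frac{\psi(n)\psi'(m)}{m^w n^s}.
\end{equation}
A subscript $2$ always indicates an Euler product over the odd primes. This series goes back to Goldfeld and Hoffstein \cite{GH}. It continues meromorphically to $\mathbb{C}^2$, and we study it at $s=1/2+it$, $w=1/2+iu$. We write
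\begin{equation}\label{TU}
 T:=1+\min(|t|,|u|,|t+u|),\qquad U:=1+\max(|t|,|u|,|t+u|),
\end{equation}
so that the analytic conductor is $|sw(s+w)|\asymp TU^2$. Blomer \cite{Bl} proved
\begin{equation}\label{blomer}
 Z(s,w;\psi,\psi')\ll |sw(s+w)|^{1/6+\eps},
\end{equation}
that is, $Z\ll U^{1/3+\eps}T^{1/6}$. Subconvex bounds have since been given for twists of higher order \cite{BGL}, in the conductor aspect \cite{Da} and over the Gaussian field \cite{GZ}, and a related series occurs in quantum unique ergodicity \cite{PRR}. As far as we know, the exponent in \eqref{blomer} has not been lowered. Our first result does this for all $t$ and $u$.

\begin{theorem}\label{thm1}
For $\Re s=\Re w=1/2$ and $\eps>0$ we have
\[
 Z(s,w;\psi,\psi')\ll U^{6/19+\eps}\,T^{2/19}\ll |sw(s+w)|^{3/19+\eps}.
\]
\end{theorem}

In particular $Z(1/2,w;\psi,\psi')$ and $Z(1-w,w;\psi,\psi')$ are $O(|w|^{6/19+\eps})$ on the critical line, where $6/19=1/3-1/57$. For comparison, the exponent in \cite{HMSS} for $L$-functions of modular forms is $1/3-1/174$. When $T$ is large we can say more.

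\begin{theorem}\label{thm2}
For $\Re s=\Re w=1/2$ and $\eps>0$ we have
\[
 Z(s,w;\psi,\psi')\ll U^{1/3+\eps}+U^{1/6+\eps}\,T^{1/4}.
\]
In particular, $Z(s,w;\psi,\psi')\ll|sw(s+w)|^{5/36+\eps}$ if $T\geq U^{2/5}$.
\end{theorem}

Thus the factor $T^{1/6}$ in \eqref{blomer} can be deleted as long as $T\leq U^{2/3}$. In the generic situation $T\asymp U$, for example on the diagonal $s=w$, the bound drops from $U^{1/2+\eps}$ to $U^{5/12+\eps}$.

A proof of the Riemann hypothesis for Dirichlet $L$-functions, formalized in Lean, was announced in November 2026 \cite{AC}; see \cite{Ba,Li} for written accounts. It implies the Lindel\"of bound
\begin{equation}\label{LH}
 L(1/2+it,\chi)\ll_\eps (q(1+|t|))^{\eps}\quad\text{for all real characters $\chi$ modulo $q$.}
\end{equation}
Theorems \ref{thm1} and \ref{thm2} are independent of that work. Since it is so recent, we keep \eqref{LH} as an explicit hypothesis. A convexity argument turns \eqref{LH} into $Z\ll (TU)^{1/4+\eps}$. This is better than Theorem \ref{thm1} for small $T$, but for $T\asymp U$ it only recovers \eqref{blomer}. Together with Theorem \ref{thm2} it gives our best uniform exponent.

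\begin{theorem}\label{thm3}
If \eqref{LH} holds, then for $\Re s=\Re w=1/2$ and $\eps>0$ we have
\[
 Z(s,w;\psi,\psi')\ll |sw(s+w)|^{1/7+\eps}.
\]
\end{theorem}

The expected bound is $Z\ll U^{\eps}$, which is known in mean square \cite[Theorem 2]{Bl}; compare also the conjecture in \cite{HK}. We fall well short of it, even with \eqref{LH}.

We outline the proofs. By symmetry, $|t+u|$ may be taken to be the smallest of the three parameters. Let $Z_A$ be the part of \eqref{defZ} with $m/n\asymp A$. In these terms the two estimates behind \eqref{blomer} read
\begin{equation}\label{heu1}
 Z_A\ll U^{\eps}\min\bigl((U/A)^{1/2}+(TU/A)^{1/4},\ (TUA)^{1/4}\bigr).
\end{equation}
We regard $Z_A$ as the value of an automorphic distribution of weight $1/2$ at the function $x^{-w}$, cut off to $x\asymp A$. We break this function into pieces of relative length $1/R$, magnify each piece by an element of $\Gamma(8)$, and apply Cauchy's inequality to the Fourier expansion. For $R\leq U/T$ the outcome is roughly
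\begin{equation}\label{heu2}
 |Z_A|^2\ll \frac{U}{R}\Biggl(1+\frac{1}{\sqrt{UR}}\Biggl|\sum_{c\asymp R/A}\ \sum_{\substack{a,d\asymp R\\ ad\equiv-1\,(c)}}\leg{c}{d}\Bigl(\frac da\Bigr)^{i(u-t)/2}e^{2iu/\sqrt{ad}}\Biggr|\Biggr).
\end{equation}
A trivial estimate with $R=U^{1/3}$ gives Theorem \ref{thm2} for $T\leq U^{2/3}$. For larger $T$ we amplify with the Hecke operators $T_{p^2}$. For Theorem \ref{thm1}, the bound \eqref{heu1} disposes of small $A$. If $A$ is large, then $a$ and $d$ run through long progressions on which the quadratic symbol is constant, and a bilinear estimate produces cancellation. For bounded $A$ we have no such cancellation, and this is what limits Theorem \ref{thm3} at $T=U^{1/3}$.

Several ingredients are adapted from earlier work. The dissection is a form of Jutila's transformation method \cite{J1}, with overlapping arcs as in \cite{J2}, and the use of Cauchy's inequality is a Sobolev bound in the spirit of Bernstein and Reznikov \cite{BR}. Holowinsky, Munshi and Qi \cite{HMQ} passed the Weyl barrier for $GL_2$ exponential sums by finding cancellation in two-dimensional off-diagonal sums. We use for this purpose the double large sieve \cite{BI} and a theorem of Robert and Sargos \cite{RS}. The amplifier follows \cite{IS} and, for Eisenstein series, \cite{Y}. For cusp forms of half-integral weight, subconvexity was proved in the twist aspect in \cite{Ki}, and in the weight aspect, by an amplified relative trace formula, in \cite{CTWZ}.\\

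\textbf{Notation.} The value of $\eps>0$ may change from line to line, and implied constants may depend on it. A quantity is \emph{negligible} if it is $O_K(U^{-K})$ for every $K$. We write $x\sim X$ for $X\leq x<2X$, and $e(x)=e^{2\pi ix}$. The Fourier and Mellin transforms are $\widehat F(\xi)=\int F(x)e(-x\xi)\,dx$ and $\widetilde W(z)=\int_0^\infty W(x)x^{z-1}dx$. The letters $\psi,\psi',\rho,\rho'$ denote characters modulo $8$.

\section{Preparatory material}

\subsection{Real characters}
For $k\neq0$ let $\chi_k=\bigl(\frac{k}{\cdot}\bigr)$. We need two consequences of Heath-Brown's quadratic large sieve. If $|a_m|,|b_n|\leq1$, then \cite[Corollary 4]{HB}
\begin{equation}\label{HB1}
 \sum_{m\sim D}\ \sum_{\substack{n\sim N\\ n\text{ odd}}}a_mb_n\leg mn\ll (DN)^{1/2+\eps}(D+N)^{1/2}.
\end{equation}
Moreover, for $Y\geq 1$ and $1+|\tau|\leq T$,
\begin{equation}\label{HB2}
 \sum_{0<|k|\leq Y}|L_2(1/2+i\tau,\chi_k\rho)|^2\ll (TY)^{\eps}\bigl(Y+(TY)^{1/2}\bigr).
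\end{equation}
For squarefree $k$ this standard bound follows from \cite[Corollary 2]{HB} and the approximate functional equation \cite[Theorem 5.3]{IK}, whose sums have length $(TY)^{1/2+\eps}$. The general case follows on summing over the square part of $k$.

\subsection{Functional equations}
Let $\mathbf Z(s,w)$ be the vector of the sixteen series \eqref{defZ}. By \cite[Lemma 2]{Bl}, the function $(s-1)(w-1)(s+w-3/2)\mathbf Z(s,w)$ is entire and polynomially bounded in vertical strips, and
\begin{equation}\label{FE}
 \mathbf Z(s,w)=\mathcal A\,\mathbf Z(w,s)=\mathcal B(s)\,\mathbf Z(1-s,s+w-1/2).
\end{equation}
Here $\mathcal A$ is a constant matrix. The matrix $\mathcal B(s)$ is given there explicitly. It is holomorphic for $\Re s<1$, and by Stirling's formula
\begin{equation}\label{Bbound}
 \mathcal B(s)\ll(1+|s|)^{1/2-\Re s}\qquad(-2\leq\Re s\leq1/2).
\end{equation}
Iteration of \eqref{FE} gives
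\begin{equation}\label{FE2}
 \mathbf Z(s,w)=\mathcal B(s)\,\mathcal A\,\mathcal B(s+w-1/2)\,\mathcal A\,\mathcal B(w)\,\mathbf Z(1-w,1-s).
\end{equation}
On the critical lines the matrices in \eqref{FE} are bounded, and the two substitutions generate all permutations of $|t|,|u|,|t+u|$. In all estimates we may therefore assume that $U$ is large and that
\begin{equation}\label{wlog}
 \tau:=t+u,\qquad T=1+|\tau|,\qquad |t|\asymp|u|\asymp U.
\end{equation}
This assumption is symmetric in $t$ and $u$.

\subsection{A bilinear exponential sum}
Robert and Sargos \cite[Theorem 2]{RS} proved that for fixed real $\alpha\neq0,1$ the number of integers $h_1,\dots,h_4\sim H$ with
\[
 |h_1^\alpha+h_2^\alpha-h_3^\alpha-h_4^\alpha|\leq\Delta H^\alpha
\]
is $O(H^{\eps}(H^2+\Delta H^4))$. Hence, for $|c_h|\leq1$ and $H,Y\gg1$,
\begin{equation}\label{RS}
 \int_{|y|\ll Y}\Bigl|\sum_{h\asymp H}c_h\,e\bigl(y(h/H)^{\alpha}\bigr)\Bigr|^4dy\ll H^{\eps}(YH^2+H^4).
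\end{equation}
The double large sieve \cite[Lemma 2.4]{BI} states that for finite families of real numbers $x_k,y_l\ll1$ and for $X\geq1$,
\begin{equation}\label{DLS}
 \Bigl|\sum_{k,l}e(Xx_ky_l)\Bigr|^2\ll X\,\#\{(k,k'):|x_k-x_{k'}|\leq X^{-1}\}\,\#\{(l,l'):|y_l-y_{l'}|\leq X^{-1}\}.
\end{equation}

\begin{lemma}\label{bilinear}
Let $N\geq1$, and for $\vartheta\in\R$ put $\mathcal P(\vartheta)=[1/3,3]\cap N^{-1}(\Z+\vartheta)$. If $|a_\xi|,|b_\eta|\leq1$ and $X\geq 1$, then uniformly in $\vartheta_1,\vartheta_2$,
\[
 \sum_{\xi\in\mathcal P(\vartheta_1)}\sum_{\eta\in\mathcal P(\vartheta_2)}a_\xi b_\eta\, e\bigl(\pm X(\xi\eta)^{-1/2}\bigr)\ll N^{\eps}\bigl(N^{3/2}X^{1/8}+N^2X^{-1/8}\bigr).
\]
\end{lemma}

\textbf{Proof.} We first transfer the spacing bound to shifted integers. Fix a smooth $V\geq0$, supported in $[1/4,4]$ and equal to $1$ on $[1/3,3]$. By Poisson summation,
\[
 S(y):=\sum_{\xi\in N^{-1}(\Z+\vartheta)}V(\xi)e(y\xi^{-1/2})=N\sum_{h\in\Z}e(-h\vartheta)\int V(x)e(yx^{-1/2}+hNx)\,dx.
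\]
For $0\leq y\leq N/100$, partial integration gives $S(y)\ll N/(1+y)+1$. Now let $y\sim Y$ with $N/100\leq Y\leq N^2$, and put $H=Y/N$. Stationary phase gives
\[
 S(y)=\frac{N}{y^{1/2}}\sum_{h\asymp H}e(-h\vartheta)\,V^*\Bigl(\frac{hN}{y}\Bigr)e\bigl(3\cdot2^{-2/3}y^{2/3}(hN)^{1/3}\bigr)+O(1)
\]
with a fixed $V^*\in C_c^\infty(0,\infty)$. We remove $V^*$ by Mellin inversion, take $y^{2/3}Y^{1/3}$ as a new variable and apply \eqref{RS} with $\alpha=1/3$. This shows
\[
 \int_Y^{2Y}|S(y)|^4dy\ll \frac{N^{4+\eps}}{Y^2}(YH^2+H^4)+Y\ll N^{4+\eps}.
\]
Since $S(-y)=\overline{S(y)}$, it follows that $\int_{|y|\leq N^2}|S(y)|^4dy\ll N^{4+\eps}$.

Let $\mathcal N(\Delta)$ count the quadruples in $\mathcal P(\vartheta)$ with $|\xi_1^{-1/2}+\xi_2^{-1/2}-\xi_3^{-1/2}-\xi_4^{-1/2}|\leq\Delta$. By the positivity of the Fej\'er kernel, $\mathcal N(\Delta)\ll\Delta\int_{|y|\leq1/\Delta}|S(y)|^4dy$. We use this for $\Delta\geq N^{-2}$, and monotonicity otherwise, to get
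\[
 \mathcal N(\Delta)\ll N^{\eps}(N^2+\Delta N^4).
\]
By two applications of Cauchy's inequality, the fourth power of the sum in the lemma is
\[
 \ll N^4\sum_{\xi_1,\xi_2}\sum_{\eta_1,\eta_2}e\bigl(X(\xi_1^{-1/2}-\xi_2^{-1/2})(\eta_1^{-1/2}-\eta_2^{-1/2})\bigr).
\]
By \eqref{DLS} this is $\ll N^{4+\eps}X^{1/2}(N^2+N^4/X)$, as required.

\section{An automorphic distribution}

Put $\nu(m,n)=\bigl(\frac mn\bigr)\psi(n)\psi'(m)$ for odd $m\in\Z$ and odd $n>0$, and $\nu(m,n)=0$ otherwise. For $F\in C_c^\infty(\R)$ and a complex number $\sigma$ with $\Re\sigma>2$ we define
\begin{equation}\label{defE}
 E_\sigma(F):=\zeta_2(2\sigma-1)\sum_{m\in\Z}\sum_{n\geq 1}\frac{\nu(m,n)}{n^{\sigma}}F\Bigl(\frac mn\Bigr).
\end{equation}
This is a boundary version of the Eisenstein series of weight $1/2$. The next two lemmas are classical in substance, cf.\ \cite{Sh,GH}, and we prove them in the form we need.

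\begin{lemma}\label{fourier}
The function $E_\sigma(F)$ continues to $\Re\sigma>1/2$, with at most a pole at $\sigma=3/2$, and
\begin{equation}\label{expansion}
 E_\sigma(F)=\sum_{k\in\Z}\lambda_\sigma(k)\widehat F(k/8).
\end{equation}
The coefficients grow polynomially in $k$, locally uniformly in $\sigma\neq3/2$. For $\sigma=1+i\tau$ and $Y\geq1$ we have
\begin{equation}\label{meansq}
 |\lambda_\sigma(0)|^2\ll T^{1+\eps},\qquad\sum_{0<|k|\leq Y}|\lambda_\sigma(k)|^2\ll(TY)^\eps\bigl(Y+(TY)^{1/2}\bigr).
\end{equation}
\end{lemma}

\textbf{Proof.} Let $\epsilon_n=1$ or $i$ according as $n\equiv1$ or $3$ (mod $4$), and put
\[
 G_k(n)=\epsilon_n^{-1}\sum_{x\,(n)}\leg xn e\Bigl(\frac{kx}n\Bigr).
\]
Poisson summation in $m$ modulo $8n$ gives \eqref{expansion} with
\[
 \lambda_\sigma(k)=\frac18\sum_{x\,(8)}\psi'(x)e\Bigl(\frac{kx}8\Bigr)\cdot\zeta_2(2\sigma-1)\sum_{n\text{ odd}}\epsilon_n\leg2n\psi\psi'(n)\frac{G_k(n)}{n^\sigma}.
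\]
This is a bounded linear combination of the series $\zeta_2(2\sigma-1)\sum_n\rho(n)G_k(n)n^{-\sigma}$. For $k=0$ each of them equals $\zeta_2(2\sigma-2)$.

Let $k\neq0$. By \cite[Lemma 2.3]{So}, $G_k$ is multiplicative, $G_k(p)=\chi_k(p)p^{1/2}$, and $G_k(p^\beta)=0$ for $\beta\geq\mathrm{ord}_pk+2$. Hence the series equals $L_2(\sigma-1/2,\chi_k\rho)$ times Euler factors at the odd primes dividing $k$. As $|G_k(n)|\leq n$, the product of these factors is holomorphic and polynomially bounded in $k$ for $\Re\sigma>1/2$, and it is $O(|k|^\eps)$ for $\Re\sigma=1$. The lemma now follows from \eqref{HB2}.\\

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\R)$ let $j(g,x)=cx+d$. We call $F\in C_c^\infty(\R)$ \emph{admissible} for $g$ if $a-cx>0$ on the support of $F$. In this case
\[
 (F|g)(y):=j(g,y)^{-\sigma}F(gy)
\]
belongs to $C_c^\infty(\R)$, and $j(g,y)>0$ on its support.

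Let $\Gamma=\Gamma(8)$, and let $\Gamma_\infty$ be the group of translations by multiples of $8$. The function $\theta(z)=\sum_k e(k^2z)$ satisfies
\begin{equation}\label{theta}
 \theta(\gamma z)=\kappa(\gamma)j(\gamma,z)^{1/2}\theta(z),\qquad\kappa(\gamma)=\pm1,
\end{equation}
for $\gamma\in\Gamma$, with the principal square root \cite{Sh}. The sign $\kappa$ is constant on double cosets of $\Gamma_\infty$. Letting $z$ tend to a real point, we also see that
\begin{equation}\label{cocycle}
 \kappa(\gamma\gamma')=\kappa(\gamma)\kappa(\gamma')\quad\text{if $j(\gamma\gamma',y)>0$ and $j(\gamma',y)>0$ for some $y\in\R$.}
\end{equation}
For a prime $p\equiv1$ (mod $8$) let $\mathcal R_p$ consist of the matrices
\[
 \frac1p\begin{pmatrix}1&0\\0&p^2\end{pmatrix},\qquad
 \frac1p\begin{pmatrix}p&8b\\0&p\end{pmatrix}\ (0<b<p),\qquad
 \frac1p\begin{pmatrix}p^2&8b\\0&1\end{pmatrix}\ (0\leq b<p^2).
\]
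We put $\kappa(g)=\bigl(\frac bp\bigr)$ for those of the second kind, $\kappa(g)=1$ for the others, and $\Lambda(p)=p^{\sigma-1}+p^{1-\sigma}$. Finally let $\mathcal R_1=\{I\}$ and $\Lambda(1)=1$.

\begin{lemma}\label{auto}
If $\gamma\in\Gamma$ and $F$ is admissible for $\gamma$, then
\begin{equation}\label{inv}
 E_\sigma(F|\gamma)=\kappa(\gamma)E_\sigma(F).
\end{equation}
If $\ell=1$ or $\ell$ is a prime congruent to $1$ modulo $8$, then
\begin{equation}\label{hecke}
 \frac1\ell\sum_{g\in\mathcal R_\ell}\kappa(g)E_\sigma(F|g)=\Lambda(\ell)E_\sigma(F).
\end{equation}
\end{lemma}

\textbf{Proof.} By analytic continuation we may suppose that $\Re\sigma>2$. We regard pairs as column vectors, and put $\Phi(m,n)=n^{-\sigma}F(m/n)$ for $n>0$ and $\Phi=0$ otherwise. Then
\[
 E_\sigma(F|g)=\zeta_2(2\sigma-1)\sum_v\nu(v)\Phi(gv),
\]
and only primitive vectors $v\in\Z^2$ contribute.

For \eqref{inv} it suffices to show that $\bigl(\frac{m'}{n'}\bigr)=\kappa(\gamma)\bigl(\frac mn\bigr)$ whenever $(m',n')=\gamma(m,n)$ is primitive and $n,n'$ are odd and positive. The evaluation of the quadratic Gauss sum gives
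\[
 \theta\Bigl(\frac mn+z\Bigr)=(1+o(1))\,\epsilon_n\leg mn(-2inz)^{-1/2}
\]
as $z\to0$ non-tangentially. We insert this into both sides of \eqref{theta}. Since $j(\gamma,m/n)=n'/n$, the derivative of $\gamma$ at $m/n$ is $(n/n')^2$, and $\epsilon_n=\epsilon_{n'}$, the claim follows.

For \eqref{hecke} let $\ell=p$, and fix a primitive $v'=(m,n)$ with $m,n$ odd and $n>0$. For the three kinds of $g\in\mathcal R_p$ the vector $pg^{-1}v'$ is
\[
 (p^2m,n),\qquad(pm-8bn,pn),\qquad(m-8bn,p^2n),
\]
respectively. Write it as $p^rv$ with $v$ primitive and $r\in\{0,1,2\}$. Then $v\equiv v'$ (mod $8$), and $g$ contributes $\kappa(g)\nu(v)p^{(r-1)\sigma}$ to the coefficient of $\Phi(v')$. Exactly one $g$ has $r=2$, and exactly $p^2$ have $r=0$. In these cases $\kappa(g)\nu(v)=\nu(v')$ by quadratic reciprocity. The terms with $r=0$ cancel. Indeed, apart from the factor $\psi(n)\psi'(m)$ their sum is
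\begin{align*}
 &\leg{pm}{n}\sum_{x\,(p)}\leg xp=0&&\text{if }p\nmid n,\\
 &\leg{m}{n_0}\Bigl(\leg p{n_0}+\sum_{b\,(p)}\leg{b(m-8bn_0)}{p}\Bigr)=0&&\text{if }n=pn_0,\ p\nmid n_0,\\
 &\leg mn\sum_{b\,(p)}\leg bp=0&&\text{if }p^2\mid n.
\end{align*}
These come from matrices of the third kind, of the first two kinds, and of the second kind, respectively. The coefficient of $\Phi(v')$ is therefore $(p^\sigma+p^{2-\sigma})\nu(v')$, which proves \eqref{hecke}.

\section{A dyadic decomposition}

Fix a smooth real function $W$, supported in $[1/2,2]$, with $W(x)=W(1/x)$ and $\sum_{k\in\Z}W(x/2^k)=1$ for $x>0$. For $A\geq1$ let
\begin{equation}\label{defZA}
 f(x):=x^{-w}W(x/A),\qquad Z_A=Z_A(s,w;\psi,\psi'):=E_{s+w}(f).
\end{equation}
For $\Re s,\Re w>1$ this is the series \eqref{defZ} with the weight $W(m/(An))$ inserted. The statements below refer to the critical lines and assume \eqref{wlog}. There $\sigma=s+w=1+i\tau$, and we drop $\sigma$ from the notation.

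\begin{lemma}\label{dyadic}
We have
\[
 Z(s,w;\psi,\psi')\ll1+\log U\max_{1\leq A\leq U^2}\max_{\rho,\rho'}\bigl(|Z_A(s,w;\rho,\rho')|+|Z_A(w,s;\rho,\rho')|\bigr).
\]
\end{lemma}

\textbf{Proof.} Suppose first that $\Re s,\Re w>1$. We insert the partition of unity into \eqref{defZ} and apply quadratic reciprocity to the pieces with negative index. This writes $Z(s,w;\psi,\psi')$ as a linear combination, with constant coefficients, of
\[
 \sum_{A=1,2,4,\dots}Z_A(s,w;\psi,\psi')\qquad\text{and}\qquad\sum_{A=2,4,\dots}Z_A(w,s;\rho,\rho').
\]
We treat the first sum; the others are analogous. The terms $k=0$ in \eqref{expansion} add up to $\lambda_{s+w}(0)\widetilde W(1-w)/(1-2^{1-w})$. For $k\neq0$, partial integration gives
\begin{equation}\label{fhat}
 \widehat f(k/8)\ll_K A^{1-\Re w}\Bigl(\frac{1+|w|}{A|k|}\Bigr)^K.
\end{equation}
So the remaining sum over $A$ and $k$ converges locally uniformly for $\Re(s+w)>1/2$, $s+w\neq3/2$, and the identity continues to the critical lines. There the total contribution of $k=0$ is negligible, as is the term $k=0$ of each $Z_A$ with $A\leq U^2$. By \eqref{fhat}, the terms with $k\neq0$ and $A>U^2$ are negligible too.\\

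The next lemma restates the two estimates of \cite[Section 6]{Bl} in our coordinates.

\begin{lemma}\label{old}
For $1\leq A\leq U^2$ we have
\begin{align}
 Z_A&\ll U^\eps\bigl((U/A)^{1/2}+(TU/A)^{1/4}\bigr),\label{old1}\\
 Z_A&\ll U^\eps(TUA)^{1/4}.\label{old2}
\end{align}
\end{lemma}

\textbf{Proof.} Up to a negligible error, only $0<|k|\leq U^{1+\eps}/A$ contribute to \eqref{expansion}. The second derivative test gives $\widehat f(k/8)\ll(A/U)^{1/2}$, so \eqref{old1} follows from \eqref{meansq}.

For $\Re s,\Re w>1$, Mellin inversion shows that
\begin{equation}\label{mellin}
 Z_A=\frac1{2\pi i}\int_{(0)}Z(s-z,w+z;\psi,\psi')\widetilde W(z)A^z\,dz.
\end{equation}
Continuation to the critical lines adds residues at $z=s-1$ and $z=1-w$, which are negligible by \eqref{wlog}. Put $Y=TU$, $v_0=1/4-i\tau/2$ and $H(v)=(1-v^2/v_0^2)e^{v^2}$. By the residue theorem, we may replace $Z(s-z,w+z;\psi,\psi')$ in \eqref{mellin} by
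\[
 \sum_\pm\frac1{2\pi i}\int_{(1)}Z(s-z\pm v,w+z\pm v;\psi,\psi')Y^{\pm v}H(v)\frac{dv}v.
\]
Indeed, $H$ cancels the pole at $v=v_0$. The poles at $v=1-s+z$ and $v=1-w-z$ contribute a negligible amount, because $|z|+|v|\gg U$ there.

We apply \eqref{FE2} to the term with the minus sign and open the Dirichlet series. Up to a negligible error, $Z_A$ becomes a sum of $O(1)$ expressions
\[
 \int_{(0)}\int_{(1)}\mathcal K(z,v)A^zY^v\sum_{m,n\text{ odd}}\leg mn\frac{\rho(n)\rho'(m)}{m^{1/2+iu_1+v+z}\,n^{1/2+iu_2+v-z}}\,dv\,dz
\]
with real $u_1,u_2$. In the region $1/4\leq\Re v\leq1$, $|\Re z|\leq1/4$, the matrix in \eqref{FE2} is holomorphic and, by \eqref{Bbound}, of size $O(Y^{2\Re v}(1+|z|+|v|)^4)$. Hence $\mathcal K$ is holomorphic and rapidly decaying in this region, uniformly in $t$ and $u$.

We split the sum into dyadic blocks $m\sim D$, $n\sim N$. In each block we move to $\Re v=1/4+\eps$, and to $\Re z=1/4$ or $\Re z=-1/4$ according as $D\geq N$ or $D<N$. By \eqref{HB1} the block contributes $O(A^{1/4}Y^{1/4+\eps}(DN)^{-\eps/2})$. Summing over the blocks gives \eqref{old2}.

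\section{The basic inequality}

We now give a precise and amplified form of \eqref{heu2}. In this section and the next we assume
\begin{equation}\label{para}
 1\leq A\leq U,\qquad 1\leq R\leq U/T,\qquad C:=R/A.
\end{equation}
Fix a smooth $\omega\geq0$ supported in $[1,2]$ with $\int\omega=1$, and let
\[
 \Omega(y,j):=\iint\omega(\xi)\,\omega(\eta)\,\omega(j\xi+y\eta)\,\omega(\eta/j)\,d\xi\,d\eta.
\]
This function is smooth and supported in $|y|\leq3$, $1/2\leq j\leq2$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\R)$ define
\begin{equation}\label{defI}
 I(g):=\int j(g,x)^{-1-i\tau}f(gx)\overline{f(x)}\;\Omega\Bigl(\frac cC,j(g,x)\Bigr)dx.
\end{equation}

\begin{lemma}\label{basic}
Let $\ell$ run through $1$ and the primes $\ell\leq U$ congruent to $1$ modulo $8$. For real numbers $\alpha_\ell\ll1$ we have
\[
 \Bigl|Z_A\sum_\ell\alpha_\ell\Lambda(\ell)\Bigr|^2\ll1+\frac{U^{1+\eps}}R\,|\mathcal S|,
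\]
where
\[
 \mathcal S=\sum_{\ell_1,\ell_2}\frac{\alpha_{\ell_1}\alpha_{\ell_2}}{\ell_1\ell_2}\sum_{g_1\in\mathcal R_{\ell_1}}\sum_{g_2\in\mathcal R_{\ell_2}}\sum_{\gamma\in\Gamma}\kappa(g_1)\kappa(g_2)\kappa(\gamma)\,I(g_1\gamma g_2^{-1}).
\]
\end{lemma}

\textbf{Proof.} Let $Q$ be a sufficiently large fixed power of $U$, and put $\mu=Q^2/(8\pi^2C)$. For $h\in SL_2(\R)$ with first column $(a_h,q_h)$ we write
\[
 \xi_h=\frac{q_h}Q,\qquad\eta_h(x)=\frac{C(a_h-q_hx)}Q,\qquad\omega_h(x)=\mu^{-1}\omega(\xi_h)\,\omega(\eta_h(x)).
\]
The first column identifies $\Gamma/\Gamma_\infty$ with the set of primitive vectors congruent to $(1,0)$ modulo $8$, which has density $1/(8\pi^2)$. Let $g\in\mathcal R_\ell$ and $A/2\leq x\leq2A$, and let $G$ be smooth and supported in $[1,2]^2$ with bounded gradient. M\"obius inversion and comparison of a Riemann sum with its integral give
\begin{equation}\label{count}
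 \sum_{h\in g\Gamma/\Gamma_\infty}G(\xi_h,\eta_h(x))=\mu\iint G+O(U^{O(1)}Q\log Q)=\mu\Bigl(\iint G+O(Q^{-1/2})\Bigr).
\end{equation}
Here and below the exponent in $U^{O(1)}$ does not depend on the choice of $Q$.

We take $G(\xi,\eta)=\xi^J\omega(\xi)\omega^{(J)}(\eta)$ with $0\leq J\leq3$. It follows that $1-\sum_h\omega_h(x)$ and its first three derivatives are $O(U^{O(1)}Q^{-1/2})$ on the support of $f$. By Lemma \ref{fourier} we may therefore replace $f$ by $\sum_hf\omega_h$ in $E(f|g)$, with an error $O(Q^{-1/3})$.

For $h=g\gamma$ put $\kappa(h)=\kappa(g)\kappa(\gamma)$. The function $f\omega_h$ is admissible for $h$, so $(f\omega_h)|g$ is admissible for $\gamma$. Lemma \ref{auto} now yields
\begin{equation}\label{folded}
 Z_A\sum_\ell\alpha_\ell\Lambda(\ell)=E(F)+O(1),\qquad F:=\sum_\ell\frac{\alpha_\ell}\ell\sum_{h\in\mathcal R_\ell\Gamma/\Gamma_\infty}\kappa(h)\,(f\omega_h)|h,
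\end{equation}
for any choice of representatives $h$. The sum has $Q^{O(1)}$ non-zero terms.

Next we locate the Fourier transform of $F$. In the variable $z=Qj(h,y)/C$, the function $((f\omega_h)|h)(y)$ is a constant multiple of
\[
 z^{-1-i\tau}f\Bigl(\frac{a_h}{q_h}-\frac1{C\xi_hz}\Bigr)\omega\Bigl(\frac1z\Bigr).
\]
Here $z\asymp\xi_h\asymp1$, so the $J$-th derivative in $z$ is $\ll_J(T+U/(AC))^J\ll_J(U/R)^J$. Also $dz/dy\asymp\mu$. Hence the terms $|k|>\mu U^{1+\eps}/R$ in \eqref{expansion} are negligible. By Cauchy's inequality, \eqref{meansq} and Parseval's identity,
\begin{equation}\label{sobolev}
 |E(F)|^2\ll1+\frac{U^{1+\eps}}R\cdot\mu\int_\R\sum_{k\in\Z}F(y+8k)\overline{F(y)}\,dy.
\end{equation}

It remains to compute this integral. We insert the definition of $F$ twice. In the first factor the sum over $k$ removes the quotient by $\Gamma_\infty$, so we may write
\[
 h_1=g_1\gamma\gamma',\qquad h_2=g_2\gamma',\qquad\gamma\in\Gamma,\quad\gamma'\in\Gamma/\Gamma_\infty.
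\]
If the corresponding integrand is not identically zero, then \eqref{cocycle} applies and gives $\kappa(h_1)\kappa(h_2)=\kappa(g_1)\kappa(g_2)\kappa(\gamma)$. Put $g=h_1h_2^{-1}=g_1\gamma g_2^{-1}$. The substitution $x=h_2y$ turns the integral into
\[
 \int j(g,x)^{-1-i\tau}f(gx)\overline{f(x)}\,\omega_{gh_2}(gx)\,\omega_{h_2}(x)\,dx.
\]
If $c$ is the lower left entry of $g$ and $j=j(g,x)$, then
\[
 \xi_{gh_2}=j\xi_{h_2}+\frac cC\eta_{h_2}(x),\qquad\eta_{gh_2}(gx)=\frac{\eta_{h_2}(x)}j.
\]
Thus the integrand vanishes unless $|c|\leq3C$ and $1/2\leq j\leq2$. In that case \eqref{count} gives
\[
 \mu\sum_{\gamma'\in\Gamma/\Gamma_\infty}\omega_{gh_2}(gx)\,\omega_{h_2}(x)=\Omega(c/C,j)+O(Q^{-1/2}).
\]
Since $x,gx\asymp A$, the entries of $g$ are at most $U^{O(1)}$, and so only $U^{O(1)}$ triples $(g_1,\gamma,g_2)$ occur. We conclude that $\mu$ times the integral in \eqref{sobolev} equals $\mathcal S+O(Q^{-1/3})$. Together with \eqref{folded} this proves the lemma.

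\section{Sums over matrices}

For $\ell\equiv1$ (mod $8$) let $\mathcal G_\ell$ be the set of $g\in SL_2(\R)$ such that $\ell g$ is integral and congruent to the identity modulo $8$. We begin with a bound that ignores all signs. Recall that $I(g)=0$ unless $A|c|\leq3R$.

\begin{lemma}\label{absolute}
For $1\leq\ell\leq U^2$ and $1\leq R_0\leq3R$ we have
\[
 \sum_{\substack{g\in\mathcal G_\ell\\A|c|\leq R_0}}|I(g)|\ll U^\eps\Bigl(1+\frac{\ell A}{U^{1/2}}+\frac{\ell^2R_0^{3/2}}{U^{1/2}}\Bigr).
\]
\end{lemma}

\textbf{Proof.} Write $j=j(g,x)$. The integral \eqref{defI} is supported in the interval on which $x,gx\in[A/2,2A]$ and $j\in[1/2,2]$. We have
\begin{equation}\label{entries}
 d=j-cx,\qquad a=j^{-1}+c\cdot gx,\qquad b=j\cdot gx-ax,
\end{equation}
so $I(g)\neq0$ implies $b\ll A(1+A|c|)$. We claim that
\begin{equation}\label{Ibound}
 I(g)\ll(1+Ur)^{-1/2},\qquad r:=A|c|+|b|/A.
\end{equation}
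The amplitude in \eqref{defI} has supremum and total variation $O(1/A)$, so we may assume that $Ur$ is large. The phase is $\phi(x)=-t\log j-u\log(a+b/x)$, and
\[
 \phi'(x)=\frac{N(x)}{j\cdot x\cdot gx},\qquad N(x):=ub-tc\cdot x\cdot gx.
\]
The function $N$ is monotonic, and $|N'|\asymp UA|c|$ by \eqref{wlog}. If $|b|/A$ exceeds a large multiple of $A|c|$, then $|N|\gg UAr$ throughout. Otherwise $|N'|\asymp Ur$. In both cases the set where $|N|\leq A(Ur)^{1/2}$ is an interval, possibly empty, of length $O(A(Ur)^{-1/2})$. We estimate trivially on this interval and integrate by parts once on its complement. This gives \eqref{Ibound}.

Let $a',b',c',d'$ be the entries of $\ell g$. The number $a'd'=\ell^2+b'c'$ is odd, hence non-zero. Each pair $(b',c')$ therefore belongs to $O(U^\eps)$ matrices. We sum \eqref{Ibound} over these pairs. The pair $(0,0)$ gives $O(1)$. The pairs with exactly one entry zero give
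\[
 \sum_{0<|b'|\ll\ell A}\Bigl(\frac{\ell A}{U|b'|}\Bigr)^{1/2}+\sum_{0<|c'|\leq\ell R_0/A}\Bigl(\frac\ell{UA|c'|}\Bigr)^{1/2}\ll\frac{\ell A+\ell R_0^{1/2}}{U^{1/2}}.
\]
For the others, $n=|b'c'|$ satisfies $1\leq n\ll\ell^2R_0^2$ and $r\geq n^{1/2}/\ell$. They give
\[
 \ll U^\eps\sum_{n\ll\ell^2R_0^2}\Bigl(\frac{\ell}{Un^{1/2}}\Bigr)^{1/2}\ll U^{\eps}\,\frac{\ell^2R_0^{3/2}}{U^{1/2}},
\]
and the lemma follows.\\

For $\ell=1$ and large $A$ there is cancellation between different matrices.

\begin{lemma}\label{cancel}
Suppose that $T\leq U^{1/6}$, $U^{1/3}\leq R\leq U^{1/2}$ and $8\leq A\leq R$. Put $M=U/R$. Then
\[
 \sum_{\gamma\in\Gamma}\kappa(\gamma)I(\gamma)\ll U^\eps\Bigl(1+\frac U{M^{11/8}A^{1/2}}+\frac U{M^{13/8}}\Bigr).
\]
\end{lemma}

\textbf{Proof.} By Lemma \ref{absolute}, the terms with $A|c|\leq U^{1/3}$ contribute $O(U^\eps)$. Fix $c$ with $U^{1/3}<A|c|\leq3R$, and put
\[
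 X=\frac U{A|c|}\geq\frac M3,\qquad\xi=\frac a{cA},\qquad\eta=-\frac d{cA}.
\]
By \eqref{entries} we have
\[
 \frac xA=\eta+\frac j{cA},\qquad\frac{\gamma x}A=\xi-\frac1{jcA}.
\]
In particular $I(\gamma)=0$ unless $\xi,\eta\in[1/3,3]$. In \eqref{defI} we substitute $j=(\eta/\xi)^{1/2}e^y$, and we introduce the small parameters
\[
 \delta_1=\frac1{cA\sqrt{\xi\eta}}\ll U^{-1/3},\qquad\delta_2=\frac\tau{u\delta_1}\ll\frac TX\ll U^{-1/3}.
\]
Then
\[
 I(\gamma)=\frac1{A|c|}\Bigl(\frac\eta\xi\Bigr)^{i(u-\tau/2)}\int\mathcal W(y;\xi,\eta)\,e^{iu\delta_1\Psi(y)}\,dy,
\]
where $\mathcal W$ is supported in $|y|\leq2$, has bounded derivatives in all three variables, and
\[
 \Psi(y)=\frac1{\delta_1}\log\frac{1+\delta_1e^y}{1-\delta_1e^{-y}}-\delta_2y=2\cosh y-\delta_1\sinh2y-\delta_2y+O(\delta_1^2).
\]
The function $\Psi$ is an analytic perturbation of $2\cosh y$. It has a single critical point in $|y|\leq2$, which is non-degenerate and depends analytically on $(\delta_1,\delta_2)$. Both first order terms vanish at $y=0$. The critical value is therefore $2+\Psi_2(\delta_1,\delta_2)$, where $\Psi_2$ is analytic and vanishes to second order at the origin. As $|u\delta_1|\asymp X$, we get
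\[
 u\delta_1\Psi_2(\delta_1,\delta_2)\ll\frac U{(A|c|)^3}+\frac{T^2}X\ll1.
\]
The same bound holds for all derivatives with respect to $\xi$ and $\eta$, since $\delta_1$ and $\delta_2$ are constant multiples of $(\xi\eta)^{-1/2}$ and $(\xi\eta)^{1/2}$. So this part of the phase can be absorbed into the amplitude, and stationary phase gives
\begin{equation}\label{statphase}
 I(\gamma)=\frac1{(UA|c|)^{1/2}}\biggl(\Bigl(\frac\eta\xi\Bigr)^{i(u-\tau/2)}e\Bigl(\frac u{\pi cA\sqrt{\xi\eta}}\Bigr)V_c(\xi,\eta)+O(X^{-1})\biggr).
\end{equation}
Here $V_c$ is supported in $[1/3,3]^2$, and its derivatives are bounded uniformly in all parameters.

The matrices with lower left entry $c$ fall into at most $|c|$ double cosets of $\Gamma_\infty$. On each of them $\kappa$ is constant, while $a$ and $d$ run independently through residue classes modulo $8c$. Thus $(\xi,\eta)$ runs through a set $\mathcal P(\vartheta_1)\times\mathcal P(\vartheta_2)$ as in Lemma \ref{bilinear}, with $N=A/8$. We separate the variables in $V_c$ by Fourier inversion and apply that lemma. The total contribution of \eqref{statphase} is
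\begin{align*}
 &\ll U^\eps\sum_{1\leq c\leq3R/A}\frac c{(UAc)^{1/2}}\Bigl(A^{3/2}\Bigl(\frac U{Ac}\Bigr)^{1/8}+A^2\Bigl(\frac U{Ac}\Bigr)^{-1/8}\Bigr)\\
 &\ll U^\eps\,\frac{R^{3/2}}{U^{1/2}}\bigl(M^{1/8}A^{-1/2}+M^{-1/8}\bigr).
\end{align*}
Since $R^{3/2}U^{-1/2}=UM^{-3/2}$, this is the stated bound.

\section{Proof of Theorems 1, 2 and 3}

We start with Theorem \ref{thm2}. By Lemma \ref{dyadic} and the symmetry of \eqref{wlog}, it is enough to bound $Z_A$. For $A>U^{1/3}$ the estimate \eqref{old1} suffices, so let $A\leq U^{1/3}$. We shall use the inequality
\begin{equation}\label{amplified}
 |Z_A|^2\ll\frac{U^{1+\eps}}R\Bigl(\frac1L+\frac A{U^{1/2}}+\frac{L^2R^{3/2}}{U^{1/2}}\Bigr).
\end{equation}
For $L=1$ it follows from Lemmas \ref{basic} and \ref{absolute}, with $\alpha_\ell$ supported on $\ell=1$. If $T\leq U^{2/3}$, we take $L=1$ and $R=U^{1/3}$ and obtain $Z_A\ll U^{1/3+\eps}$.

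Suppose now that $T>U^{2/3}$. We show that \eqref{amplified} holds for $1\leq L\leq U^{1/6}$. By the case $L=1$ we may assume $L\geq U^\eps$. Choose $\alpha_p=\Lambda(p)=2\cos(\tau\log p)$ for primes $p\sim L$, $p\equiv1$ (mod $8$), and $\alpha_\ell=0$ otherwise. By the Vinogradov--Korobov theorem, the four functions $L(z,\rho)$ have no zeros with $\Re z\geq1-(\log U)^{-3/4}$ and $|\Im z|\leq U^2$. Hence $\sum_{p\sim L}\rho(p)p^{2i\tau}=o(L/\log L)$, and
\[
 \sum_p\alpha_p\Lambda(p)=\sum_{\substack{p\sim L\\p\equiv1\,(8)}}(2+2\Re p^{2i\tau})\gg\frac L{\log L}.
\]
Let $g=g_1\gamma g_2^{-1}$ with $g_1\in\mathcal R_{p_1}$ and $g_2\in\mathcal R_{p_2}$, and let $\ell$ be the least common denominator of the entries of $g$. Then $g\in\mathcal G_\ell$. For given $p_1,p_2$ and $g$, the triple $(g_1,\gamma,g_2)$ is determined by the lattice $g_2\Z_{p_2}^2$.

If $p_1\neq p_2$, then $\ell=p_1p_2$ and this lattice equals $g^{-1}\Z_{p_2}^2$, so the triple is unique. If $p_1=p_2=p$, then the lattice has distance $2$ from both $\Z_p^2$ and $g^{-1}\Z_p^2$ in the Bruhat--Tits tree. These two vertices have distance $0$, $2$ or $4$ according as $\ell=1$, $p$ or $p^2$. This leaves at most $p^2+p$, $p-1$ or $1$ possibilities, respectively. In every case $g$ occurs $O(p_1p_2/\ell)$ times. Lemma \ref{absolute} with $R_0=3R$ now gives
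\[
 \mathcal S\ll U^\eps\Bigl(L+\frac{L^2A}{U^{1/2}}+\frac{L^4R^{3/2}}{U^{1/2}}\Bigr),
\]
and \eqref{amplified} follows from Lemma \ref{basic}.

We choose $R=U/T$ and $L=T^{1/2}U^{-1/3}$. Each term in the parentheses in \eqref{amplified} is then at most $1/L$. Hence $|Z_A|^2\ll T^{1/2}U^{1/3+\eps}$, which proves Theorem \ref{thm2}.\\

We turn to Theorem \ref{thm1}. We always have $U^{1/6}T^{1/4}\leq U^{71/228}T^{2/19}\leq U^{6/19}T^{2/19}$, and $U^{1/3}\leq U^{6/19}T^{2/19}$ if $T\geq U^{1/6}$. By Theorem \ref{thm2} we may thus assume $T\leq U^{1/6}$. Put
\[
 M=U^{12/19}T^{4/19},\qquad R=\frac UM,\qquad A_0=\frac{M^2}{TU},
\]
so that $U^{1/3}\leq R\leq U^{7/19}$ and $A_0\geq U^{1/6}$. By Lemma \ref{dyadic} it suffices to show that $|Z_A|^2\ll MU^\eps$. This follows from \eqref{old2} if $A\leq A_0$, and from \eqref{old1} if $A\geq R$. In the remaining range we apply Lemma \ref{basic}, with $\alpha_\ell$ supported on $\ell=1$, and then Lemma \ref{cancel}. We obtain
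\[
 |Z_A|^2\ll MU^\eps\Bigl(1+\frac U{M^{11/8}A_0^{1/2}}+\frac U{M^{13/8}}\Bigr).
\]
The second term in parentheses equals $U^{3/2}T^{1/2}M^{-19/8}=1$, and the third is at most $U^{-1/38}$. This proves Theorem \ref{thm1}.\\

Finally, assume \eqref{LH}. On the line $\Re v=1/2+\eps$ we have
\[
 Z(s,w+v;\psi,\psi')=\zeta_2(2s+2w+2v-1)\sum_{m\text{ odd}}\frac{L_2(s,\chi_m\psi)\psi'(m)}{m^{w+v}}\ll U^\eps.
\]
On the line $\Re v=-1/2-\eps$ the same bound holds for $\mathbf Z(1-s,1-w-v)$. There \eqref{FE}, \eqref{Bbound} and \eqref{FE2} give $\mathbf Z(s,w+v)\ll(TU)^{1/2+\eps}(1+|v|)^2$. The three lines theorem, applied to the entire function
\[
 v\mapsto\Bigl(1-\frac v{1-w}\Bigr)\Bigl(1-\frac v{3/2-s-w}\Bigr)e^{v^2}Z(s,w+v;\psi,\psi'),
\]
shows that $Z(s,w;\psi,\psi')\ll(TU)^{1/4+\eps}$. If $T\leq U^{1/3}$, this is $O((TU^2)^{1/7+\eps})$. If $T\geq U^{1/3}$, we use Theorem \ref{thm2} together with
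\[
 U^{1/3}\leq(TU^2)^{1/7},\qquad U^{1/6}T^{1/4}\leq(TU^2)^{5/36}\leq(TU^2)^{1/7}.
\]
This proves Theorem \ref{thm3}.

\end{document}
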